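\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\newcommand{\Jf}{J_{\mathrm{free}}}
\allowdisplaybreaks

\title{On Soliton Resolution for the Toda Lattice with Slowly Decaying Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite energy solution of the Toda lattice resolves into solitons and a uniformly vanishing remainder, and we extend this to all data in $\ell^p$, $p<\infty$, which some nonzero polynomial in the shift maps into $\ell^2$.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Toda lattice $\ddot q_n=e^{q_{n-1}-q_n}-e^{q_n-q_{n+1}}$, $n\in\mathbb Z$. In the variables $a_n=e^{(q_n-q_{n+1})/2}$, $b_n=-\dot q_n$ it reads
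\begin{equation}\label{toda}
\dot a_n=\tfrac12a_n(b_{n+1}-b_n),\qquad \dot b_n=a_n^2-a_{n-1}^2,
\end{equation}
and its state is the Jacobi matrix
\[
(Ju)_n=a_nu_{n+1}+a_{n-1}u_{n-1}+b_nu_n
\]
on $\ell^2(\mathbb Z)$. Initial data will always be bounded, with $\inf_na_n>0$. Then \eqref{toda} has a unique global bounded solution, and the operators $J(t)$ are unitarily equivalent; see \cite[Chapters~12, 13]{Teschl} for background. The lattice at rest is the matrix $\Jf$ with $a\equiv1$, $b\equiv0$, and we measure the deviation from it by $x_n=(a_n-1,b_n)$. The conserved energy is $\sum_nh_n$, where
\[
h_n=\tfrac12b_n^2+a_n^2-1-\log a_n^2 .
\]
It is finite exactly when $x\in\ell^2$.

For $\lambda=\pm2\cosh\kappa$ with $\kappa>0$, the soliton $x_n=s^\lambda(n-\xi)$ is given by
\begin{equation}\label{sol}
a_n^2=1+\frac{\sinh^2\kappa}{\cosh^2\kappa(n-\xi)},\qquad
b_n=\frac{\pm\sinh^2\kappa}{\cosh\kappa(n-\xi)\,\cosh\kappa(n-1-\xi)} .
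\end{equation}
Its spectrum is $[-2,2]\cup\{\lambda\}$, and $\xi$ moves with velocity $c(\lambda)=\mp\kappa^{-1}\sinh\kappa$.

Suppose that $x_n(0)\to0$ as $|n|\to\infty$. Let $\lambda_1,\lambda_2,\dots$ be the eigenvalues of $J(0)$ outside $[-2,2]$. They are simple and may be infinite in number, in which case $|\lambda_j|\to2$. We say that the solution \emph{resolves into solitons} if there are real functions $\xi_j(t)$ with $\xi_j(t)/t\to c(\lambda_j)$ as $t\to\infty$ such that the remainders
\[
r_n^N(t)=x_n(t)-\sum_{j\le N}s^{\lambda_j}(n-\xi_j(t))
\]
obey
\begin{equation}\label{res}
\lim_{N\to\infty}\limsup_{t\to\infty}\|r^N(t)\|_{\ell^\infty}=0 .
\end{equation}
With finitely many eigenvalues, \eqref{res} says that $x(t)$ minus the sum of all the solitons tends to zero uniformly. The soliton resolution conjecture, surveyed in \cite{Tao}, takes the following form in the energy space of the Toda lattice.

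\begin{conj}\label{C}
Every solution of \eqref{toda} with finite energy resolves into solitons.
\end{conj}

Inverse scattering does not apply at this rate of decay. There may be infinitely many solitons, and there may be singular spectrum inside $[-2,2]$. We prove the conjecture for a larger class of data, which comes from the theory of higher-order Szeg\H o theorems. Write $(Sx)_n=x_{n+1}$.

\begin{thm}\label{T1}
Suppose that, for some $p<\infty$ and some nonzero polynomial $Q$,
\begin{equation}\label{class}
x(0)\in\ell^p\quad\text{and}\quad Q(S)x(0)\in\ell^2 .
\end{equation}
Then the solution resolves into solitons.
\end{thm}

Conjecture~\ref{C} is the case $p=2$, $Q=1$. Condition \eqref{class} also admits finite sums of terms $(1+|n|)^{-\gamma}\cos(\theta n+\theta')$ with arbitrarily small $\gamma>0$, plus any $\ell^2$ sequence.

For finite energy we can also say where the energy goes. Let $m_n^+(z)$ and $m_n^-(z)$ be the $(n,n)$ entries of the resolvents of the restrictions $J_{\ge n}$ and $J_{\le n}$, and put
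\[
M_n^+=a_n^2m^+_{n+1},\qquad M_n^-=z-b_n+a_{n-1}^2m^-_{n-1},\qquad G_n=-\frac1{M_n^++M_n^-}.
\]
Thus $G_n=\langle\delta_n,(J-z)^{-1}\delta_n\rangle$. Without an index, $M^\pm$ and $G$ refer to $n=0$ and $t=0$. At real $E$ we always take boundary values from $\mathbb C_+$. The transmission probability is
\[
T(E)=4|G(E)|^2\Im M^+(E)\Im M^-(E)\in[0,1].
\]
Let $\mathcal E(\pm2\cosh\kappa)=\sinh2\kappa-2\kappa$, and let $d\omega=\frac1{2\pi}\sqrt{4-E^2}\,dE$ on $[-2,2]$.

\begin{thm}\label{T2}
Let $x(0)\in\ell^2$. For every real $v$ different from all $c(\lambda_j)$,
\begin{equation}\label{energy}
\lim_{t\to\infty}\sum_{n>vt}h_n(t)=\sum_{c(\lambda_j)>v}\mathcal E(\lambda_j)+\int_{E<-2v}\log\frac1{T(E)}\,d\omega(E).
\end{equation}
Moreover, \eqref{res} holds in the norm of $\ell^q$ for every $q>2$, and in the norm of $\ell^2(\{|n|>t\})$.
\end{thm}

It follows that the second condition in \eqref{class} cannot be dropped, and that Conjecture~\ref{C} is sharp on the $\ell^p$ scale.

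\begin{cor}
There is a solution with $x(0)\in\bigcap_{p>2}\ell^p$ which does not resolve into solitons.
\end{cor}

\begin{proof}
Let $\hat x(t)$ be the solution whose data differ from $\Jf$ only in $a_0=\frac12$. Its Jacobi matrix has norm $2$, so there are no $\lambda_j$. By Theorem~\ref{T2} and the symmetry $(a,b,t)\mapsto(a,-b,-t)$, there are $t_k\ge k$ with $\|\hat x(-t_k)\|_{\ell^{2+1/k}}\le2^{-k}$.

Apply Gronwall's inequality in the norm $\sup_ne^{-|n|}|x_n|$. It gives $R_k$ such that any data with $\|x(0)\|_\infty\le\frac12$ which agree with $\hat x(-t_k)$ on $[-R_k,R_k]$ satisfy $a_0(t_k)<\frac34$. Place translates of these finite pieces on disjoint intervals, and put $x_n(0)=0$ elsewhere. Then $x(0)\in\ell^p$ for all $p>2$, and $\inf_na_n(t_k)<\frac34$ for all $k$. This contradicts \eqref{res}, since solitons have $a_n\ge1$.
\end{proof}

Both theorems rest on a result which assumes no decay. A \emph{limit point} is an entrywise limit $\tilde J$ of $S^{n_k}J(t_k)S^{-n_k}$ with $|n_k|+|t_k|\to\infty$. A Jacobi matrix is \emph{reflectionless} on a set if $M_n^+=-\overline{M_n^-}$ almost everywhere on that set, for all $n$. The solitons and $\Jf$ are reflectionless on $(-2,2)$.

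\begin{thm}\label{T3}
If $\log\Im M^+$ and $\log\Im M^-$ are locally integrable on an open set $\Omega\subset\mathbb R$, then every limit point is reflectionless on $\Omega$.
\end{thm}

The link between \eqref{class} and Theorem~\ref{T3} is an idea of Lukic \cite{Lukic13}. He used a B\'ezout identity to split a sequence obeying \eqref{class} into components, one for each zero of $Q$, and proposed that each component governs the Szeg\H o integral at its own point. In Section~\ref{S2} we use a smooth version of this splitting to prove the local Szeg\H o condition away from the resonances between components. The excluded points matter: Yan \cite{Yan} used such a resonance to disprove the conjecture made in \cite{Lukic13}. A finite exceptional set is harmless for us.

Long-time asymptotics for \eqref{toda} were obtained by Kamvissis \cite{Kamvissis} and Kr\"uger--Teschl \cite{KT1,KT2} by Riemann--Hilbert methods, which require at least $\sum|n||x_n|<\infty$. Asymptotic stability of one soliton is due to Mizumachi--Pego \cite{MP} in weighted spaces and to Mizumachi \cite{Mizumachi} in the energy space; see \cite{BHW} for multisolitons. We know of no earlier result for arbitrary finite energy data, or for the class \eqref{class}. For recent work with slowly decaying data for other integrable equations, see \cite{Chen,TZ}.

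For $t_k=0$, Theorem~\ref{T3} is a special case of Remling's theorem \cite{Remling11}, which is our model. Its proof uses that transfer matrices in $n$ map a half-plane into itself. Transfer matrices in $t$ lack this property, so we argue differently. The invariance of $T$ under the flow appears in \cite{Remling15}, and the separation of an outer factor from an analytic phase is in the spirit of Denisov--Kupin \cite{DK}. The iteration in Section~\ref{S2} is related to \cite{Lukic11}. The entropy estimate there follows the approach of Killip \cite{Killip} and Denisov \cite{Denisov}; see \cite{GZ,KaSh} for related results.

Two questions are left open. Inside the cone $|n|<t$ we determine the energy distribution of the remainder, but not its oscillatory profile. We also do not know whether Theorem~\ref{T3} holds on the whole set where $\Im M^\pm>0$, as it does for $t_k=0$.

\section{Decomposition and the local Szeg\H o condition}\label{S2}

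Throughout, $y=\Im z$. For $z\notin[-2,2]$, let $\zeta(z)$ be the root of $\zeta^2+z\zeta+1=0$ with $|\zeta|<1$. It equals $m_n^\pm$ for $\Jf$. It continues analytically from $\mathbb C_+$ across $(-2,2)$, where $\zeta(-2\cos\theta)=e^{i\theta}$ for $0<\theta<\pi$.

If $f$ is smooth on $\partial\mathbb D$ with Fourier coefficients $f_k$, then $f(S)=\sum f_kS^k$ is bounded on $\ell^q$ for $1\le q\le\infty$. A bounded sequence $u$ has \emph{frequencies in} a closed set $K\subset\partial\mathbb D$ if the distribution $\sum u_ne^{-in\theta}$ is supported in $K$. In that case $f(S)u$ has frequencies in $K$ and depends only on the values of $f$ near $K$. A product of sequences with frequencies in $K$ and $K'$ has frequencies in the product set $KK'$. We write $K^j$ for the $j$-fold product set.

Let $x$ obey \eqref{class}; we may assume $p\ge2$. Let $\Lambda=\{e^{i\theta_1},\dots,e^{i\theta_l}\}$ be the set of zeros of $Q$ on $\partial\mathbb D$, and let $K$ be a closed neighborhood of $\Lambda$. Choose smooth $\chi_1,\dots,\chi_l$ with disjoint supports in $K$ such that $\chi_i=1$ near $e^{i\theta_i}$. Then
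\[
UQ+\chi_1+\dots+\chi_l=1
\]
with a smooth function $U$. This identity replaces the polynomial one in \cite[Section~2]{Lukic13}, and it gives
\begin{equation}\label{dec}
x=\beta^{(0)}+\beta^{(1)}+\dots+\beta^{(l)},\qquad \beta^{(0)}=U(S)Q(S)x,\quad \beta^{(i)}=\chi_i(S)x .
\end{equation}
Here $\beta^{(0)}\in\ell^2$, while $\beta^{(1)},\dots,\beta^{(l)}$ lie in $\ell^p$ and have frequencies in $K$.

\begin{thm}\label{TS}
If \eqref{class} holds, then $\log\Im M^\pm$ are locally integrable on the complement of a finite set in $(-2,2)$.
\end{thm}

The functions $m_n=m_n^+$ obey $1/m_n=b_n-z-a_n^2m_{n+1}$. We first show that it is enough to solve this recursion up to an error in $\ell^2$.

\begin{lemma}\label{LS}
Let $D$ be a disc centered at $E_0\in\mathbb R$. For $n\ge n_0$, let $\mu_n$ be analytic in $D$, with $|\mu_n|\le C$ and $\Im\mu_n\ge c>0$. Suppose that
\[
e_n=1/\mu_n-(b_n-z-a_n^2\mu_{n+1})
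\]
obeys $\sup_{z\in D}\sum_n|e_n(z)|^2<\infty$. Then $\log\Im M^+$ is integrable near $E_0$.
\end{lemma}

\begin{proof}
After shrinking $D$ we have $\sum_n\sup_D|e_n|^2<\infty$, and after increasing $n_0$ all $e_n$ are small. Fix $N>n_0$. Let $\hat m_n$, $n\le N$, solve the exact recursion with $\hat m_N=i$. These functions are analytic in $\mathbb C_+$, and they are continuous with positive imaginary part on $\overline{\mathbb C_+}$. All constants below are independent of $N$.

For $z\in D\cap\mathbb C_+$, let $\rho_n$ be the hyperbolic distance between $\hat m_n$ and $\mu_n$ in $\mathbb C_+$. Both points lie in the hyperbolically convex half-disc $|w|\le C/y$. On this half-disc, $w\mapsto z-b_n+a_n^2w$ shrinks hyperbolic lengths by a factor at most $1-cy^2$. Since $w\mapsto-1/w$ is an isometry,
\[
\rho_n\le(1-cy^2)\rho_{n+1}+C|e_n|,\qquad\text{and so}\qquad\|\rho\|_{\ell^2}\le Cy^{-2}.
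\]
With the notation $f^*(z)=\overline{f(\bar z)}$, put
\[
d_n=\frac1{\hat m_n-\mu_n^*}-\frac1{\mu_n-\mu_n^*},\qquad F=\sum_{n=n_0}^{N-1}a_n^{-2}e_n^*d_{n+1}.
\]
Since $\Im\mu_n^*\le-c$, we have $|d_n|\le C\min(1,|\hat m_n-\mu_n|)\le C\rho_n$. Hence $|F(z)|\le Cy^{-2}$.

For real $z\in D$, the recursions give
\begin{align*}
\Im\hat m_n&=|\hat m_n|^2a_n^2\Im\hat m_{n+1},\\
\Im\mu_n&=|\mu_n|^2(a_n^2\Im\mu_{n+1}-\Im e_n),\\
\hat m_n-\bar\mu_n&=\hat m_n\bar\mu_n\bigl(a_n^2(\hat m_{n+1}-\bar\mu_{n+1})+\bar e_n\bigr).
\end{align*}
Therefore $Y_n=\log(\Im\hat m_n\Im\mu_n/|\hat m_n-\bar\mu_n|^2)$ obeys
\begin{align*}
Y_n-Y_{n+1}&=\log\Bigl(1-\frac{\Im e_n}{a_n^2\Im\mu_{n+1}}\Bigr)-2\log\Bigl|1+\frac{\bar e_n}{a_n^2(\hat m_{n+1}-\bar\mu_{n+1})}\Bigr|\\
&=-2\Re(a_n^{-2}\bar e_nd_{n+1})+O(|e_n|^2).
\end{align*}
Since $Y_N=O(1)$ and $|\hat m_{n_0}-\bar\mu_{n_0}|\ge c$, summation gives $\log\Im\hat m_{n_0}\ge-C-2\Re F$.

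Take $E_1<E_0<E_2$ in $D$, and let $W(z)=(z-E_1)^2(z-E_2)^2$. On the upper semicircle with diameter $[E_1,E_2]$ we have $|WF|\le C$. By Cauchy's theorem,
\[
\int_{E_1}^{E_2}W\log\Im\hat m_{n_0}\,dE\ge-C .
\]
As $N\to\infty$, $\hat m_{n_0}\to m_{n_0}$ in $\mathbb C_+$, so the representing measures converge vaguely. Relative entropy is weakly upper semicontinuous \cite[Section~5]{KS}, so the same lower bound holds for $m_{n_0}$. Finally, $\Im m_n=|m_n|^2a_n^2\Im m_{n+1}$ a.e., and $\log|m_n|$ is locally integrable. The conclusion therefore passes from $m_{n_0}$ to $M^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TS}]
Reflection of the lattice preserves \eqref{class}, with $Q$ reversed, so it suffices to treat $M^+$. Let $r$ be the largest integer less than $p/2$. Exclude the finitely many $E\in(-2,2)$ with $\zeta(E)^{-2}\in\Lambda\cup\dots\cup\Lambda^r$, and let $E_0$ be any other point of $(-2,2)$. Choose $K$ so small that $\zeta(E_0)^{-2}\notin K\cup\dots\cup K^r$.

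Write $(\alpha,\beta)=\beta^{(1)}+\dots+\beta^{(l)}$ for the sum in \eqref{dec}. Insert $\mu=\zeta+\sum_{j=1}^r\tau^j\mu^{(j)}$ into
\begin{equation}\label{formal}
\mu\cdot\bigl(\tau\beta-z-(1+\tau\alpha)^2S\mu\bigr)-1 .
\end{equation}
The coefficient of $\tau^0$ vanishes. For $1\le j\le r$, the coefficient of $\tau^j$ is
\[
\zeta^{-1}(1-\zeta^2S)\mu^{(j)}+f^{(j)} .
\]
Here $f^{(j)}$ is a linear combination of products of $\alpha$, $\beta$, $\mu^{(i)}$, $S\mu^{(i)}$ with $i<j$. Each product has total weight $j$, if $\alpha,\beta$ are given weight $1$ and $\mu^{(i)}$ weight $i$.

Suppose that $\mu^{(i)}\in\ell^{p/i}$ has frequencies in $K^i$ for $i<j$. Then $f^{(j)}\in\ell^{p/j}$ has frequencies in $K^j$. Let $\eta$ be a smooth cutoff equal to $1$ near $K^j$ and to $0$ near $\zeta(E_0)^{-2}$, and define
\[
\mu^{(j)}=-\zeta\,g_z(S)f^{(j)},\qquad g_z(w)=\frac{\eta(w)}{1-\zeta(z)^2w}.
\]
This cancels the coefficient of $\tau^j$. Moreover, $\mu^{(j)}$ has frequencies in $K^j$, and it is an analytic $\ell^{p/j}$-valued function of $z$ near $E_0$. This completes the induction.

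Now set $\tau=1$. The remaining terms of \eqref{formal} have weight at least $p/2$, so they lie in $\ell^2$. Replacing $(1+\alpha,\beta)$ by $(a,b)$ adds $O(|\beta^{(0)}_n|)$, which is also in $\ell^2$. Since $\mu_n\to\zeta$ uniformly on a small disc about $E_0$, Lemma~\ref{LS} applies.
\end{proof}

\section{Proof of Theorem~\ref{T3}}\label{S3}

We use the following facts about the Lax pair \cite[Chapter~12]{Teschl}. The system
\begin{equation}\label{lax}
J(t)\psi=z\psi,\qquad\dot\psi_n=\tfrac12(a_n\psi_{n+1}-a_{n-1}\psi_{n-1})
\end{equation}
has exactly one solution for each value of $(\psi_0,a_0\psi_1)$ at $t=0$. This solution is entire in $z$, and it is real when $z$ and that value are real. Wronskians do not depend on $n$ or $t$. A solution which is square summable at $\pm\infty$ for $t=0$ stays so for all $t$. From \eqref{toda} and \eqref{lax},
\begin{equation}\label{ode}
\frac d{dt}\begin{pmatrix}\psi_n\\a_n\psi_{n+1}\end{pmatrix}
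=\begin{pmatrix}-\frac12(z-b_n)&1\\-a_n^2&\frac12(z-b_n)\end{pmatrix}
\begin{pmatrix}\psi_n\\a_n\psi_{n+1}\end{pmatrix}.
\end{equation}

For $z\notin\mathbb R$, let $\psi^\pm$ be the solutions with initial values $(1,\mp M^\pm)$. They are square summable at $\pm\infty$, so $a_n\psi^\pm_{n+1}=\mp M_n^\pm(t)\psi_n^\pm$. Constancy of Wronskians gives
\begin{equation}\label{wr}
\psi_n^+(t)\psi_n^-(t)=G_n(t)/G,\qquad|\psi_n^\pm(t)|^2\Im M_n^\pm(t)=\Im M^\pm ,
\end{equation}
where the second identity holds for a.e.\ real $z$. Also,
\begin{equation}\label{steps}
\frac{\psi^+_{n+1}}{\psi^+_n}=-a_nm^+_{n+1},\qquad\frac{\dot\psi^+_n}{\psi^+_n}=-M_n^+-\frac{z-b_n}2 .
\end{equation}

Fix a sequence defining a limit point $\tilde J$, and a bounded open interval $I$ with $\bar I\subset\Omega$. We write $n,t$ for $n_k,t_k$ and put $L=|n|+|t|$. Limits are taken as $k\to\infty$, along subsequences when necessary, and constants do not depend on $k$. Fix $\epsilon\in\{0,1,-1\}$, and define
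\[
u^\pm=\psi^\pm_n+\epsilon a_n\psi^\pm_{n+1},\qquad g=Gu^+u^- .
\]
By \eqref{wr} and the formula for the Green function,
\begin{equation}\label{g}
g=-\frac{(1-\epsilon M_n^+(t))(1+\epsilon M_n^-(t))}{M_n^+(t)+M_n^-(t)}=\langle f,(J(t)-z)^{-1}f\rangle-\epsilon,
\end{equation}
where $f=\delta_n+\epsilon a_n\delta_{n+1}$. Thus $g$ is a Herglotz function, with $cy\le\Im g\le|g|\le C/y$ on bounded subsets of $\mathbb C_+$. It converges to the corresponding function $\tilde g$ of $\tilde J$ at the site $0$. Since $\log g$ has bounded imaginary part, $(\log g)/(z+i)$ is bounded in $H^2(\mathbb C_+)$. Hence
\begin{equation}\label{logg}
\log|g|\to\log|\tilde g|\quad\text{weakly in $L^2$ of every bounded interval.}
\end{equation}
Our goal is to show that $\Re\tilde g=0$ a.e.\ on $I$.

We have $u^\pm=A\mp M^\pm B$, where $A$ and $B$ are entire and real on $\mathbb R$. Direct computation from this gives, a.e.\ on $\mathbb R$,
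\begin{align}
\Im g&=w_+|u^+|^2+w_-|u^-|^2,&w_\pm&=|G|^2\Im M^\mp,\label{img}\\
\overline{u^\pm}&=(1-\gamma_\pm)u^\pm+\gamma_\pm u^\mp,&\gamma_\pm&=-2iG\Im M^\pm.\label{lin}
\end{align}
The coefficients $w_\pm$ and $\gamma_\pm$ do not depend on $k$, and $\log w_\pm\in L^1(I)$ by hypothesis. Since $\int\Im g\,dE\le\pi\|f\|^2$, \eqref{img} implies
\begin{equation}\label{L2}
\int_Iw_\pm|u^\pm|^2\,dE\le C .
\end{equation}
So the functions $\log_+|u^\pm|$ are uniformly integrable on $I$. Together with $u^+u^-=g/G$ and \eqref{logg}, this shows that $\log|u^\pm|$ are bounded in $L^1(I)$. Define the outer functions
\[
O^\pm(z)=\exp\Bigl(\frac1{\pi i}\int_I\frac{\log|u^\pm(E)|}{E-z}\,dE\Bigr).
\]
Their exponents are bounded by $C/y$.

\begin{lemma}\label{Lphase}
We have $u^\pm=O^\pm e^{i\Phi^\pm}$, where $\Phi^\pm$ are analytic in $\mathbb C_+\cup I\cup\mathbb C_-$ and real on $I$. Along a subsequence, locally uniformly in this domain,
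\[
\Phi^+/L\to\tilde\Phi,\qquad\Phi^++\Phi^-\to\tilde\Theta,
\]
and $\tilde\Phi$ is not constant.
\end{lemma}

\begin{proof}
Define $\log u^+$ in $\mathbb C_+$ as follows. Use \eqref{steps} along the path $(0,0)\to(n,0)\to(n,t)$, and then add $\log(1-\epsilon M_n^+(t))$, always taking principal logarithms. Put $\log u^-=\log g-\log G-\log u^+$ and $i\Phi^\pm=\log u^\pm-\log O^\pm$.

Let $D$ be the upper half-disc with diameter $I$. Herglotz functions are outer in $D$, and entire functions are bounded there. So $u^\pm$ belong to the Smirnov class of $D$; see \cite[Chapter~II]{Garnett}. Their product $g/G$ is outer, so each of them is outer. Hence $\log|u^\pm/O^\pm|$ is the Poisson integral in $D$ of boundary values which vanish on $I$. The reflection principle gives the continuation of $\Phi^\pm$.

On bounded subsets of $\mathbb C_+$ we have $cy\le|m^+_j|\le1/y$, and \eqref{g} gives $cy^3\le|1-\epsilon M_n^+(t)|\le C/y$. Also, $\inf_ja_j(0)>0$. Consequently $|\Phi^+|\le CL/|y|$ and $|\Phi^++\Phi^-|\le C/|y|$ on bounded sets. A family of analytic functions bounded by $C/|y|$ is locally bounded near $I$. To see this, multiply by $(z-E_1)(z-E_2)$ and use the maximum principle on the disc with diameter $[E_1,E_2]\subset I$. Montel's theorem now gives the limits.

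Finally, \eqref{steps} gives $\log u^+=-\frac12tz-n\log z+O(L)$ for $z=iy$ with $y$ large, uniformly in $k$. Since $|n|/L+|t|/L=1$, the function $\tilde\Phi$ is unbounded.
\end{proof}

Let $D_\pm$ be the outer function with modulus $w_\pm^{1/2}$ on $I$ and $1$ elsewhere. By \eqref{L2}, the functions $F^\pm=D_\pm O^\pm/(z+i)$ are bounded in $H^2(\mathbb C_+)$, so we may assume that they converge weakly. Then $O^\pm\to\tilde O^\pm$ pointwise in $\mathbb C_+$. The boundary values converge weakly in $L^2(\Sigma)$ for every set $\Sigma\subset I$ on which $w_\pm$, $1/w_\pm$ and $\gamma_\pm$ are bounded, and such sets exhaust $I$ up to a null set. Passing to the limit in $g=Gu^+u^-$ in $\mathbb C_+$, we get
\begin{equation}\label{prod}
\tilde g=G\,\tilde O^+\tilde O^-e^{i\tilde\Theta}.
\end{equation}

Let $I'\subset I$ be a compact interval on which $\tilde\Phi'>0$. For large $k$ and a fixed small $y_0$, we have $\Im\Phi^+(E+iy)\ge cLy$ whenever $E\in I'$ and $0\le y\le y_0$. Also $|F^+|\le Cy^{-1/2}$. For $[E_1,E_2]\subset I'$, move the contour to the other three sides of $[E_1,E_2]\times[0,y_0]$. This gives
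\[
\Bigl|\int_{E_1}^{E_2}F^+e^{2i\Phi^+}\,dE\Bigr|\le C\int_0^{y_0}y^{-1/2}e^{-2cLy}\,dy+Ce^{-2cLy_0}\to0 .
\]
Thus $F^+e^{2i\Phi^+}\to0$ weakly in $L^2(I')$. Now multiply \eqref{lin} by $e^{i\Phi^+}$:
\[
\overline{O^+}=(1-\gamma_+)O^+e^{2i\Phi^+}+\gamma_+O^-e^{i(\Phi^++\Phi^-)} .
\]
Weak limits in $L^2(\Sigma\cap I')$ give $\overline{\tilde O^+}=\gamma_+\tilde O^-e^{i\tilde\Theta}$ a.e.\ on $I'$. Where $\tilde\Phi'<0$, the same argument applies with the signs exchanged, because $\Phi^-/L\to-\tilde\Phi$. By \eqref{prod},
\begin{equation}\label{key}
\tilde g=\frac{i\,|\tilde O^\pm|^2}{2\Im M^\pm}\qquad\text{a.e.\ on }\{E\in I:\pm\tilde\Phi'(E)>0\}.
\end{equation}
The zeros of $\tilde\Phi'$ are isolated, so $\Re\tilde g=0$ a.e.\ on $I$.

Take $\epsilon=0$ in \eqref{g} to see that $\tilde M_0^++\tilde M_0^-$ is imaginary a.e.\ on $I$. Subtract the cases $\epsilon=\pm1$ to see that $\tilde M_0^+-\tilde M_0^-$ is real there. Hence $\tilde M_0^+=-\overline{\tilde M_0^-}$. Shifts of $\tilde J$ are also limit points, so the same holds at every site. This proves Theorem~\ref{T3}.

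We record one more fact for Section~\ref{S5}:
\begin{equation}\label{weaklog}
\log|u^\pm|\,dE\to\log|\tilde O^\pm|\,dE\quad\text{weakly as measures on }\bar I .
\end{equation}
Indeed, any weak limits $\sigma^\pm$ have Poisson integrals $\log|\tilde O^\pm|$, which identifies their absolutely continuous parts. Their singular parts are nonpositive, by the uniform integrability of $\log_+|u^\pm|$. By \eqref{logg}, $\sigma^++\sigma^-$ is absolutely continuous, so both singular parts vanish.

\section{Proof of Theorem~\ref{T1}}\label{S4}

Assume \eqref{class} and $t\ge0$. By Theorems~\ref{TS} and~\ref{T3}, every limit point $\tilde J$ is reflectionless on $(-2,2)$. Since $\tilde M_n^++\tilde M_n^-\ne0$ a.e., this forces $\Im\tilde M_n^+>0$ a.e.\ there, and so $\tilde a_n>0$. By compactness,
\begin{equation}\label{inf}
\inf_{n\in\mathbb Z,\ t\ge0}a_n(t)>0 .
\end{equation}
Strong convergence also gives $\sigma(\tilde J)\subset[-2,2]\cup\{\lambda_j\}_j$. The next lemma is classical (compare \cite[Chapter~8]{Teschl}), and we include its short proof.

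\begin{lemma}\label{Lclass}
Let $J$ be reflectionless on $(-2,2)$, with spectrum contained in $[-2,2]\cup\{\lambda\}$, where $|\lambda|>2$. Then $J=\Jf$, or $J$ is given by \eqref{sol} for some $\xi$.
\end{lemma}

\begin{proof}
By symmetry, assume $\lambda>2$. The function $G_0$ has argument $\pi/2$ on $(-2,2)$. It is real and increasing between points of the spectrum. Its exponential Herglotz representation is therefore
\[
G_0(z)=-\frac{z-\mu}{(z-\lambda)\sqrt{z^2-4}}
\]
for some $\mu\in[2,\lambda]$, and expansion at infinity gives $b_0=\lambda-\mu$.

The measures of $M_0^+$ and $M_0^-$ add up to the measure of $-1/G_0$. The latter is absolutely continuous, except for an atom at $\mu$ when $2<\mu<\lambda$. The absolutely continuous part is shared equally, because $J$ is reflectionless. The atom belongs to only one of the two measures, since otherwise $\mu$ would be an eigenvalue of $J$.

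The pair $M_0^\pm$ determines $J$. So there are at most two matrices for each $b_0\in(0,\lambda-2)$, and at most one for each of $b_0=0$ and $b_0=\lambda-2$. The matrix $\Jf$ has $b_0=0$. In \eqref{sol}, $b_0$ takes the value $\lambda-2$ at $\xi=-\frac12$, and it takes each value in $(0,\lambda-2)$ twice. These matrices therefore exhaust all the possibilities.
\end{proof}

Let $\varphi_j(t)$ be a normalized real eigenvector of $J(t)$ for $\lambda_j$, chosen to solve \eqref{lax}. Let $X_j(t)$ be a site where $|\varphi_j(t)|$ is largest. The Combes--Thomas estimate, applied to the Riesz projection at $\lambda_j$, gives $|\varphi_{j,n}\varphi_{j,n'}|\le C_je^{-c_j|n-n'|}$ uniformly in $t$. Hence
\begin{equation}\label{loc}
|\varphi_{j,n}(t)|^2\le C_je^{-c_j|n-X_j(t)|},\qquad\inf_t|\varphi_{j,X_j(t)}(t)|>0 .
\end{equation}
Riesz projections converge strongly along any sequence which defines a limit point $\tilde J$. So $\lambda_j\in\sigma(\tilde J)$ if $n_k-X_j(t_k)$ is bounded, and $\lambda_j\notin\sigma(\tilde J)$ if $|n_k-X_j(t_k)|\to\infty$. By Lemma~\ref{Lclass},
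\begin{equation}\label{free}
\tilde J=\Jf\quad\text{if }|n_k-X_j(t_k)|\to\infty\text{ for every }j .
\end{equation}

\begin{lemma}\label{Lvel}
Let $\Gamma(z;n,t)=n\log|\zeta|-t\Re(\zeta+z/2)$. For each $z\notin\mathbb R$, as $L=|n|+t\to\infty$,
\begin{equation}\label{growth}
\log|\psi_n^\pm(t)|=\pm\Gamma(z;n,t)+o(L).
\end{equation}
Moreover, $X_j(t)/t\to c(\lambda_j)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Fix $z$ and a small $\delta>0$. Call $(n,t)$ bad if $|x_n(t)|+|M_n^+(t)-\zeta|>\delta$. By \eqref{free} and compactness, there is an $R$ such that every bad point obeys $|n|+t\le R$, or $|n-X_j(t)|\le R$ for some $j\le R$. So at each time there are at most $C_\delta$ bad sites.

By averaging, there is an $n'\in[0,L]$ for which $\{t'\in[0,t]:(n',t')\text{ is bad}\}$ has measure at most $C_\delta$. Use \eqref{steps} along the path $(0,0)\to(n',0)\to(n',t)\to(n,t)$. At good points, the increments and the time derivative of $\log|\psi^+|$ differ from those of $\Gamma$ by $O(\delta)$. At bad points they are bounded, by \eqref{inf}. The total error is $O(\delta L+C_\delta)$. This proves \eqref{growth} for $\psi^+$, and \eqref{wr} gives it for $\psi^-$.

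Now fix $j$. The functions $M^\pm$ are meromorphic near $\lambda_j$. If $M^\pm$ has a pole at $\lambda_j$, multiply $\psi^\pm$ by $z-\lambda_j$. The resulting solutions are analytic on a small closed disc about $\lambda_j$, and at the center they are nonzero constant multiples of $\varphi_j$. By the recurrence at $t=0$ and by \eqref{ode}, they are bounded by $Ce^{CL}$ on the disc.

Take $n=X_j(t)$, and apply the sub-mean value inequality to the logarithms of their moduli. The function $\Gamma$ is harmonic on the disc. So \eqref{loc}, \eqref{growth} and Fatou's lemma give
\[
-C\le\pm\Gamma(\lambda_j;X_j(t),t)+o(L)
\]
for both signs. For $\lambda_j=\pm2\cosh\kappa$ we have $\Gamma(\lambda_j;n,t)=-\kappa(n-c(\lambda_j)t)$, and the claim follows.
\end{proof}

Distinct eigenvalues have distinct velocities. So a limit point with $t_k\to\infty$ has at most one eigenvalue outside $[-2,2]$, and by Lemma~\ref{Lclass} it is $\Jf$ or a soliton.

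In particular, the accumulation points of $S^{X_j(t)}x(t)$ as $t\to\infty$, in the product topology, are solitons $s^{\lambda_j}(\cdot-\xi)$. They form a compact set which does not contain $0$, so their parameters $\xi$ lie in a compact interval. Fix a metric for the product topology. Choose $\xi_j(t)-X_j(t)$ in that interval so as to minimize the distance from the corresponding soliton to $S^{X_j(t)}x(t)$. Then $\xi_j(t)/t\to c(\lambda_j)$, and for every $R$,
\begin{equation}\label{window}
\max_{|n-\xi_j(t)|\le R}|x_n(t)-s^{\lambda_j}(n-\xi_j(t))|\to0 .
\end{equation}

Let $t_k\to\infty$, let $n_k$ be arbitrary, and pass to a subsequence. If $n_k-\xi_j(t_k)$ is bounded for some $j\le N$, then $r^N_{n_k}(t_k)\to0$ by \eqref{window}. Otherwise the first $N$ solitons tend to zero at $n_k$, and the limit point is $\Jf$ or a soliton with $j>N$. Therefore
\[
\limsup_{t\to\infty}\|r^N(t)\|_{\ell^\infty}\le\sup_{j>N}\ \sup_{\xi\in\mathbb R}|s^{\lambda_j}(\xi)| .
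\]
By \eqref{sol}, the right side tends to zero as $N\to\infty$. This proves Theorem~\ref{T1}.

\section{Proof of Theorem~\ref{T2}}\label{S5}

We use the sum rule of Killip--Simon \cite{KS}. For a half-line Jacobi matrix with $x\in\ell^2$ and Weyl function $m$, it states that
\begin{equation}\label{KS}
\sum_nh_n=\int\log\frac{\Im\zeta}{\Im m}\,d\omega+\sum_\lambda\mathcal E(\lambda),
\end{equation}
where $\lambda$ runs over the eigenvalues outside $[-2,2]$. By interlacing, it follows that $\sum_j\mathcal E(\lambda_j)<\infty$.

Let $n=\lfloor vt\rfloor$ and $t\to\infty$. By Lemma~\ref{Lvel} and \eqref{free}, the only limit point is $\Jf$. In particular, $x_n(t)$ and $x_{n-1}(t)$ tend to zero. Applying \eqref{KS} to $J(t)_{\ge n+1}$ and $J(t)_{\le n-1}$ gives
\begin{equation}\label{split}
\sum_{k>n}h_k(t)=Z^++\mathcal E^++o(1),\qquad\sum_{k\le n}h_k(t)=Z^-+\mathcal E^-+o(1).
\end{equation}
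Here $\mathcal E^\pm$ are the eigenvalue sums of the two restrictions, and
\[
Z^\pm=\int\log\frac{\Im\zeta}{\Im M_n^\pm(t)}\,d\omega .
\]

The direct sum of the two restrictions is a compression of $J(t)$. By the min-max principle, $\mathcal E^++\mathcal E^-\le\sum_j\mathcal E(\lambda_j)$. If $\pm(c(\lambda_j)-v)>0$, then \eqref{loc} shows that $\varphi_j(t)$ is an approximate eigenvector of the corresponding restriction. That restriction thus has an eigenvalue tending to $\lambda_j$. The two bounds together give
\begin{equation}\label{eig}
\mathcal E^\pm\to\sum_{\pm(c(\lambda_j)-v)>0}\mathcal E(\lambda_j).
\end{equation}

For $Z^\pm$ we use Section~\ref{S3} with $\epsilon=0$. In this case $u^\pm=\psi^\pm_n(t)$, $g=G_n(t)$, and $|\tilde g|=1/(2\Im\zeta)$ on $(-2,2)$. By \eqref{wr}, $T=4|g|^2\Im M_n^+(t)\Im M_n^-(t)$. So \eqref{log g} implies
\begin{equation}\label{sum}
Z^++Z^-\to\int\log\frac1T\,d\omega<\infty .
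\end{equation}

Write $\zeta=e^{i\theta}$. Then $\Gamma=-\Im(n\theta-t\sin\theta)$. By \eqref{growth}, $\tilde\Phi$ is a positive multiple of $v\theta-\sin\theta$, up to an additive constant. Hence $\tilde\Phi'(E)$ has the sign of $E+2v$. For $E<-2v$, \eqref{prod} and \eqref{key} give
\[
|\tilde O^+|^2=\frac{|\tilde g|}{2|G|^2\Im M^-}=\frac{\Im M^+}{T\Im\zeta}.
\]
Let $0\le\eta\le1$ be continuous, with compact support in $\{E\in(-2,2):E<-2v\}$. Since $p=2$, the exceptional set in Theorem~\ref{TS} is empty. By \eqref{wr} and \eqref{weaklog},
\[
\int\eta\log\frac{\Im\zeta}{\Im M_n^+(t)}\,d\omega\to\int\eta\log\frac1T\,d\omega .
\]
The limit does not depend on the subsequence, so this holds as $t\to\infty$.

Let $\nu_t$ be the measure representing $M_n^+(t)$. It converges weakly to $\omega$, and $d\omega=\pi^{-1}\Im\zeta\,dE$. The inequality $\log w\ge1-1/w$ therefore gives
\[
\int(1-\eta)\log\frac{\Im\zeta}{\Im M_n^+(t)}\,d\omega\ge\int(1-\eta)\,d\omega-\int(1-\eta)\,d\nu_t\to0 .
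\]
Letting $\eta$ increase to $1$, we obtain $\liminf Z^+\ge\int_{E<-2v}\log(1/T)\,d\omega$. In the same way, $\liminf Z^-\ge\int_{E>-2v}\log(1/T)\,d\omega$. By \eqref{sum}, both $Z^+$ and $Z^-$ converge to these lower bounds. With \eqref{split} and \eqref{eig}, this proves \eqref{energy} and its counterpart for $n\le vt$.

It remains to treat the other norms. By \eqref{inf} and boundedness, $h_n$ is comparable to $|x_n|^2$. Applied to a soliton, for which $T=1$, the formulas just proved show that its energy is $\mathcal E(\lambda)$. Since the solitons separate, $\limsup_t\|r^N(t)\|_{\ell^2}$ is bounded independently of $N$. Interpolation with \eqref{res} gives the claim for $\ell^q$.

Finally, $|c(\lambda_j)|>1$ for all $j$, so the cases $v=\pm1$ give
\[
\sum_{|n|>t}h_n(t)\to\sum_j\mathcal E(\lambda_j).
\]
By \eqref{window}, $r^N(t)\to0$ on the windows $|n-\xi_j(t)|\le R$, $j\le N$. As $t\to\infty$ and then $R\to\infty$, the energy in these windows tends to $\sum_{j\le N}\mathcal E(\lambda_j)$, and the $\ell^2$ norm of the first $N$ solitons outside them tends to zero. Hence
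\[
\limsup_{t\to\infty}\sum_{|n|>t}|r_n^N(t)|^2\le C\sum_{j>N}\mathcal E(\lambda_j),
\]
and the right side tends to zero as $N\to\infty$. This proves Theorem~\ref{T2}.

\end{document}
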